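\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathcal M}
\newcommand{\B}{\mathcal B}
\newcommand{\E}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\tin}{{\mathrm{in}}}
\newcommand{\tout}{{\mathrm{out}}}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\arccosh}{arccosh}
\DeclareMathOperator{\sech}{sech}

\begin{document}

\title{Traveling 3D Muskat Bubbles of Unbounded Genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider bubbles that move with constant velocity and fixed shape through a three-dimensional porous medium under gravity and surface tension. The sphere is such a bubble. We prove that it is never the only one. For every nonzero density jump, all values of the viscosities and the surface tension, and every prescribed volume, there are connected, smooth, embedded traveling bubbles of genus $5N+1$ for all large $N$. Thus Alexandrov's rigidity theorem fails under arbitrarily weak gravity. The proof joins four Delaunay tori by chains of spheres and catenoidal necks, which are kept under tension by the flow that the bubble itself generates.
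\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A drop of oil in water-saturated sand rises because it is lighter than its surroundings, and it holds together because of capillarity. The Muskat problem describes this motion. Two immiscible fluids occupy a bounded region $D^\tin(t)\subset\R^3$ and its exterior $D^\tout(t)$, and each obeys Darcy's law,
\begin{equation}\label{darcy}
\frac{\mu^j}{\kappa}u^j=-\nabla p^j-g\rho^je_3,\qquad \nabla\cdot u^j=0\quad\text{in }D^j(t),\qquad j\in\{\tin,\tout\}.
\end{equation}
Here $\kappa>0$ is the permeability, $g>0$ is the gravitational constant, $\mu^\tout>0$ and $\mu^\tin\ge0$ are the viscosities, and $\rho^j$ are the densities. We write $[\rho]=\rho^\tout-\rho^\tin$. The velocity vanishes at infinity. The interface moves with the common normal velocity of the two fluids, and on it
\begin{equation}\label{LY}
p^\tin-p^\tout=\frac\sigma2H,\qquad\sigma>0,
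\end{equation}
where $H$ is the sum of the principal curvatures, equal to $2$ on the unit sphere.

Every ball solves this problem by translating vertically. The first question about the dynamics of large perturbations is whether there are other states in which a bubble can remain. Without gravity there are none, by Alexandrov's theorem \cite{Al}. We show that with any amount of gravity there are infinitely many, with unbounded topological complexity.

\subsection{State of the art}

In the plane, the stability of the translating circle was studied in \cite{CP,YT,GGPS1,GGPS2}. Other traveling shapes have been sought since Taylor and Saffman \cite{TS} found translating ellipses for $\sigma=0$. Formal and numerical work \cite{Tan,GLM} predicted that surface tension selects discrete branches of non-circular bubbles. This was recently proved by Baroncini, Garc\'ia and Garc\'ia-Ju\'arez \cite{BGG}. Their bubbles are planar, simply connected and close to the circle, and each branch is constructed for sufficiently small surface tension.

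In three dimensions, Gancedo, Garc\'ia-Ju\'arez, Haziot, Patel and Strain \cite{GGHPS} proved that, for equal viscosities and all values of the remaining parameters, the translating sphere attracts every small Lipschitz perturbation. That theorem is the starting point of this paper. To our knowledge, no other connected traveling bubble with $\sigma>0$ was known in $\R^3$, for any value of the parameters.

Our method belongs to the theory of gluing for constant mean curvature surfaces. We use the force balancing of Kapouleas \cite{Kap}, the flux formula of \cite{KKS}, and weighted estimates on catenoidal necks of the kind used in \cite{MPP}. Chains of spheres balanced by an ambient field appear in \cite{BM,Bu}, and bent unduloids with prescribed mean curvature in \cite{CM}. The closest nonlocal constructions concern the liquid drop model, where Coulomb repulsion supports a Delaunay torus \cite{dPMZ} or two spheres joined by a neck \cite{dPFM}.

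The Darcy problem has no such repulsion. Distant parts of a bubble interact as dipoles, and the resulting force has no sign. Moreover, a thin ring tends to contract, and at fixed volume its curvature is much weaker than the hydrodynamic forces. We therefore need a cross-section that is pulled apart at every contact, feels no torque, and has a sideways force that can be tuned through zero. The main new ingredient is such a cross-section: four parallel unduloids at the vertices of a kite, tied together by five chains of spheres. The eccentricity of the unduloids is the tuning parameter.

\subsection{Outline of the paper}

The rest of this section reduces the problem to an equation on the interface and states the theorem. Section \ref{sec:und} treats unduloids and the flow past them. Section \ref{sec:conf} constructs the balanced configuration. In Section \ref{sec:lin} we insert the necks and invert the linearized operator. Section \ref{sec:nonlin} estimates the nonlinear and nonlocal terms and computes the forces. The theorem is proved in Section \ref{sec:proof} by one application of Schauder's fixed point theorem.

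\subsection{The traveling bubble equation}

A \emph{traveling bubble} is a bounded domain $\Omega\subset\R^3$ with smooth, connected, embedded boundary such that $D^\tin(t)=\Omega+tU$ is a solution for some $U\in\R^3$. Let $\nu$ be the outer normal of $\Omega$, and let $\phi_U$ solve
\[
\Delta\phi_U=0\ \text{ in }\R^3\setminus\overline\Omega,\qquad\partial_\nu\phi_U=U\cdot\nu\ \text{ on }\partial\Omega,\qquad\phi_U\to0\ \text{ at infinity}.
\]
The following reduction is classical; see \cite[Section 2.1]{BGG}. Uniqueness for the Neumann problem gives $u^\tin=U$ and $u^\tout=\nabla\phi_U$. When $\mu^\tin=0$, the inner pressure is simply hydrostatic. Computing the pressures from \eqref{darcy} and inserting them in \eqref{LY}, we see that $\Omega$ is a traveling bubble if and only if
\begin{equation}\label{TW}
\frac\sigma2H=\mathrm{const}+\Big(g[\rho]e_3-\frac{\mu^\tin}\kappa U\Big)\cdot X+\frac{\mu^\tout}\kappa\phi_U,\qquad X\in\partial\Omega.
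\end{equation}

\subsubsection{Main Theorem}

\begin{thm}\label{main}
Let $\sigma,\kappa,g,\mu^\tout>0$, $\mu^\tin\ge0$ and $V>0$.
\begin{enumerate}
\item If $[\rho]\neq0$, there is $N_0$ such that, for every integer $N\ge N_0$, there exists a traveling bubble of volume $V$ whose boundary has genus $5N+1$. It moves vertically with nonzero speed, and it is invariant under the rotation of angle $2\pi/N$ about a vertical axis.
\item If $[\rho]=0$, every traveling bubble is a ball at rest.
\end{enumerate}
\end{thm}

\begin{remark}
No smallness or largeness is assumed. In particular, the stability theorem of \cite{GGHPS} has no global counterpart for any nonzero density jump, even among connected bubbles whose solutions stay smooth for all time.
\end{remark}

\begin{remark}
The bubbles have diameter comparable to $N^{2/3}$ and area comparable to $N^{1/3}$. The relative oscillation of their mean curvature is $O(N^{-2/3})$. We make no claim about their stability, and we do not decide which small genera occur.
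\end{remark}

Part (2) is immediate. Multiply \eqref{TW} by $U\cdot\nu$ and integrate. Since $\int H\nu=0$, we get $\mu^\tin|U|^2|\Omega|+\mu^\tout\int|\nabla\phi_U|^2=0$. Hence $\phi_U=0$ and $U=0$. Then $H$ is constant, and \cite{Al} applies.

For part (1), a reflection allows us to assume $[\rho]>0$. Set
\[
\mu=\frac{\mu^\tin}{\mu^\tout},\qquad\beta=\frac{2g[\rho]V^{2/3}}\sigma,\qquad\phi=\phi_{e_3}.
\]
It suffices to find a domain $\Omega$ of any volume, and a number $a>0$, such that
\begin{equation}\label{red}
H=\mathrm{const}+\lambda\,(aX_3+\phi)\quad\text{on }\partial\Omega,\qquad\lambda=\frac{\beta}{(a+\mu)|\Omega|^{2/3}}.
\end{equation}
Indeed, the dilate of $\Omega$ with volume $V$ then satisfies \eqref{TW} with $U=\kappa g[\rho](\mu^\tin+a\mu^\tout)^{-1}e_3$.

\section{Analysis on unduloids}\label{sec:und}

We use coordinates $(y,s)\in\C\times\R$ with $y=y_1+iy_2$. Later $y_1$ will be the height and $y_2$ the radial direction. Vectors in the $y$-plane are written as complex numbers, and $\nu_y=\nu_1+i\nu_2$. A function or a set is \emph{even} if it is invariant under $s\mapsto-s$.

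\subsection{Geometry and Jacobi fields}

The solid unduloid with eccentricity $e$ and $H=2$ is $T=\{|y|\le\varrho_e(s)\}$, where $\varrho=\varrho_e$ is the even solution of
\begin{equation}\label{del}
\frac1{\varrho(1+\varrho'^2)^{1/2}}-\frac{\varrho''}{(1+\varrho'^2)^{3/2}}=2,\qquad\varrho(0)=\frac{1+e}2.
\end{equation}
We call it a \emph{tube}, and we always take $0.22\le e\le0.25$. By Delaunay's construction \cite{Ee}, $\varrho$ has period
\[
P=P(e)=2\int_0^{\pi/2}(1-e^2\sin^2\theta)^{1/2}d\theta,\qquad P'(e)<0.
\]
Its maximum is $(1+e)/2$, at $s=0$, and its minimum is $(1-e)/2$, at $s=P/2$.

By \eqref{del}, the curvature of the profile satisfies $\varrho''(1+\varrho'^2)^{-3/2}\le2e/(1-e)\le2/3$. Compare the profile with a unit circle. It follows that a unit ball tangent to $T$ from outside, at a point with $s\in\frac P2\Z$, meets $T$ only at that point. The two surfaces separate quadratically there.

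For an odd integer $n\ge9$ we put
\[
\ell=nP,\qquad\M=\C\times(\R/\ell\Z).
\]
The \emph{mirror planes} $s=0$ and $s=\ell/2$ cut $T$ in discs of radii $(1+e)/2$ and $(1-e)/2$, respectively. We denote the Jacobi operator of a surface by $J=\Delta+|\mathrm{II}|^2$.

\begin{lemma}\label{jacobi}
Let $D\subset\M$ be a tube, or a unit ball centered on a mirror plane. The even solutions of $Jw=0$ on $\partial D$ are the functions $c_1\nu_1+c_2\nu_2$, $c\in\R^2$.
\end{lemma}

\begin{proof}
For the ball this is the description of the first spherical harmonics. For the tube, expand in the angle $\arg y$. In the modes $\pm1$, the equation has the positive periodic solution $(1+\varrho'^2)^{-1/2}$, which is therefore the ground state. So these modes contribute exactly $\nu_1$ and $\nu_2$, and the higher modes contribute nothing. In the mode $0$, the even solutions on $\R$ are the multiples of $(1+\varrho'^2)^{-1/2}\partial_e\varrho$. They are not $\ell$-periodic, because $\partial_e\varrho(s+\ell)-\partial_e\varrho(s)=-nP'(e)\varrho'(s)$.
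\end{proof}

\subsection{Flow past parallel tubes}

In this subsection everything is $P$-periodic in $s$, and integrals are taken over one period. Outside finitely many disjoint tubes, Neumann data with zero mean on each tube determine a harmonic function of finite Dirichlet energy, up to a constant. This follows from the Lax--Milgram lemma. By Fourier expansion, a periodic harmonic function of finite energy equals a constant plus $O(|y|^{-1})$ at infinity, and its gradient is $O(|y|^{-2})$. Hence Green's identities for such functions have no terms at infinity.

Let $\phi^i$, $i=1,2$, be the decaying solution outside the single tube $T$ with $\partial_\nu\phi^i=\nu_i$. It is the product of $y_i$ and a function of $(|y|,s)$. Let $v$ be the volume of $T$ per unit length, and let $m=P^{-1}\int|\nabla\phi^1|^2>0$. Then
\begin{equation}\label{single}
\int_{\partial T}\phi^i\nu_j=-Pm\,\delta_{ij},\qquad\phi^1=-\gamma\RE\frac1y+O(e^{-c_0|y|}),\qquad2\pi\gamma=v+m.
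\end{equation}
The expansion comes from separation of variables in $|y|\ge1$, and it can be differentiated. The value of $\gamma$ comes from Green's identity for $\phi^1$ and $y_1$. The positive numbers $v,m,\gamma$ depend continuously on $e$.

\begin{lemma}\label{dipole}
Let $z=(z_1,\dots,z_4)$ range over a compact set of quadruples of distinct points, and put $z_{jk}=z_j-z_k$. For large $d$, let $T_j=T+dz_j$, and let $\phi^0$ be the solution outside $\bigcup T_j$ with $\partial_\nu\phi^0=\nu_1$. Then, for every $a\in\R$,
\[
\frac1P\int_{\partial T_j}(ay_1+\phi^0)\,\nu_y=av-m+\frac{2\pi\gamma^2}{d^2}\Big(\sum_{k\ne j}\bar z_{jk}^{\,-2}+O(d^{-2})\Big),
\]
uniformly in $z$ and $e$.
\end{lemma}

\begin{proof}
We use the method of reflections. Let $\phi^i_k$ be the translate of $\phi^i$ by $dz_k$, and put
\[
h_j=\sum_{k\ne j}\phi^1_k,\qquad u=\phi^0-\sum_k\phi^1_k.
\]
On $\partial T_j$ we have $\partial_\nu u=-\partial_\nu h_j$, which is $O(d^{-2})$ and has zero mean. The energy identity and the trace and Poincar\'e inequalities near each tube give $\|\nabla u\|_{L^2}\le Cd^{-2}$. So on each $\partial T_k$, the function $u$ is within $Cd^{-2}$ of its mean in $L^2$.

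Apply Green's identity to $u$ and $\phi^i_j$. On $\partial T_k$ with $k\ne j$, both normal derivatives have zero mean and size $O(d^{-2})$, and both functions are within $O(d^{-2})$ of constants. Therefore
\[
\int_{\partial T_j}u\,\nu_i=-\int_{\partial T_j}\phi^i_j\,\partial_\nu h_j+O(d^{-4}).
\]
By \eqref{single}, up to an error $O(d^{-4})$ in $C^1(T_j)$, the function $h_j$ is a harmonic polynomial of degree two in $y-dz_j$. Its gradient on the axis is $G=\gamma d^{-2}\sum_{k\ne j}\bar z_{jk}^{\,-2}$. Only the linear part of this polynomial has the same angular frequency as $\nu_i$ and $\phi^i_j$. Thus
\[
\int_{\partial T_j}h_j\nu_y=PvG+O(d^{-4}),\qquad\int_{\partial T_j}u\,\nu_y=PmG+O(d^{-4}).
\]
Adding $\int_{\partial T_j}(ay_1+\phi^1_j)\nu_y=P(av-m)$ gives the result.
\end{proof}

\section{The balanced configuration}\label{sec:conf}

\subsection{Four dipoles}

Consider the kite and the five edges
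\[
z^*=\big(\tfrac92,-\tfrac12,i,-i\big),\qquad\E=\{13,14,23,24,34\}.
\]
For $z$ near $z^*$, tensions $t=(t_{jk})\in\R^\E$ and $A\in\R$, we define the model forces
\begin{equation}\label{model}
f_j(z,t,A)=A+\sum_{k\ne j}\bar z_{jk}^{\,-2}+\sum_{k:\,jk\in\E}t_{jk}\frac{z_k-z_j}{|z_k-z_j|}\in\C,
\end{equation}
where edges are unordered. Let $z_c=\frac14\sum z_j$ and
\[
S=\sum_{j<k}z_{jk}^{-2},\qquad Q=\sum_{j<k}(z_j+z_k-2z_c)\,z_{jk}^{-2}.
\]
The total sideways force and the total torque do not depend on $(t,A)$:
\begin{equation}\label{SQ}
\IM\sum_jf_j=-2\IM S,\qquad\IM\sum_j\overline{(z_j-z_c)}\,f_j=-\IM Q.
\end{equation}

Put $K(x)=(x-i)^{-2}$. On a symmetric kite $(x_1,x_2,i,-i)$ with $x_1,x_2$ real,
\begin{align*}
S&=(x_1-x_2)^{-2}-\tfrac14+2\RE\big(K(x_1)+K(x_2)\big),\\
Q&=\tfrac{x_1+x_2}2\big((x_1-x_2)^{-2}+\tfrac14\big)+(x_1-x_2)\RE\big(K(x_1)-K(x_2)\big)-2\IM\big(K(x_1)+K(x_2)\big).
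\end{align*}
We have
\[
K(\tfrac92)=\tfrac{308+144i}{7225},\quad K(-\tfrac12)=-\tfrac{12+16i}{25},\quad K'(\tfrac92)=-\tfrac{9936+7648i}{614125},\quad K'(-\tfrac12)=\tfrac{-176+32i}{125}.
\]
Let $S_0,Q_0$ be the values of $S,Q$ at $z^*$, and let $S_j,Q_j$ be their derivatives in $z_j$ there. These are rational numbers. To within $10^{-5}$,
\[
\begin{aligned}
S_0&=-1.08474,&S_1&=-0.04836,&S_2&=-2.8,\\
Q_0&=4.43329,&Q_1&=0.57964,&Q_2&=6.18237.
\end{aligned}
\]
We need two consequences of these values.

First, the kite is in equilibrium with positive tensions. Take $A^*=-S_0/2=0.542\ldots$. The first two terms of \eqref{model} then sum to zero over $j$, and to within $10^{-5}$ they equal $0.66763$, $-0.37763$ and $-0.145\pm0.62007i$. Solving at $z_1$, at $z_2$, and then at $z_3$, we find that $f(z^*,t^*,A^*)=0$ with
\begin{equation}\label{tension}
t^*_{13}=t^*_{14}=0.341\ldots,\qquad t^*_{23}=t^*_{24}=0.422\ldots,\qquad t^*_{34}=0.168\ldots
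\end{equation}

Second, consider the affine map
\begin{equation}\label{affine}
\mathcal A(\alpha,e)=\Big(\tfrac{\sqrt{85}}2S_1e-\tfrac{\sqrt5}2S_2-2S_0\alpha,\ \ \tfrac{\sqrt{85}}2Q_1e-\tfrac{\sqrt5}2Q_2-Q_0\alpha\Big).
\end{equation}
Since $Q_0S_1-2S_0Q_1=1.043\ldots$ is nonzero, $\mathcal A$ is invertible. Since $Q_0S_2-2S_0Q_2=0.999\ldots$, its zero $(\alpha^*,e^*)$ satisfies
\begin{equation}\label{estar}
e^*=\frac1{\sqrt{17}}\,\frac{Q_0S_2-2S_0Q_2}{Q_0S_1-2S_0Q_1}=0.232\ldots
\end{equation}

\subsection{Chains of balls}\label{chains}

Let $d$ be a large integer. We realize the edge $jk$ by a chain of $M_{jk}$ unit balls, where
\[
M_{13}=M_{14}=\lfloor d\sqrt{85}/4\rfloor,\qquad M_{24}=\lfloor d\sqrt5/4\rfloor,\qquad M_{23}=M_{24}+1,\qquad M_{34}=d.
\]
The chains $14$ and $34$ are centered on the plane $s=0$. The chains $13$, $23$ and $24$ are centered on the plane $s=\ell/2$.

The configuration depends on parameters $p=(\xi,t,A,\alpha,e)$, where $\xi$ has one complex entry for each ball. They range over the compact convex set
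\[
\B=\{p:|p-p^*|_\infty\le1/100\},\qquad p^*=(0,t^*,A^*,\alpha^*,e^*).
\]
By \eqref{tension} and \eqref{estar}, on $\B$ we have $t_{jk}>0.1$, $A>0$ and $0.22\le e\le0.25$.

Fix an edge $jk$ with $j<k$, and drop it from the notation. Put
\[
\zeta_i=1+d^{-3}(\xi_1+\dots+\xi_i)=1+O(d^{-2}),\qquad0\le i\le M.
\]
In the mirror plane, the chain is described by a polygon from $dz_j$ to $dz_k$ with sides numbered $0,\dots,M$. Its interior vertices are the centers of the balls. The $i$-th side has direction $\omega\zeta_i/|\zeta_i|$, where $|\omega|=1$. Its length is the sum of the radii of the two discs centered at its endpoints, each being the section of a ball or of a tube.

The distance $L_{jk}$ between the ends of the polygon does not depend on $\omega$. It equals $2M+1\pm e+O(d^{-3})$, with the plus sign in the plane $s=0$. In particular,
\begin{equation}\label{lengths}
L_{jk}=d|z^*_{jk}|+O(1),\qquad L_{14}-L_{13}=2e+O(d^{-3}),\qquad L_{24}-L_{23}=-2+O(d^{-3}).
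\end{equation}
There is a unique $z=z(p)$ near $z^*$ such that
\[
d|z_{jk}|=L_{jk}\quad(jk\in\E),\qquad z_3=-z_4\in ie^{i\alpha/d}\,\R_+.
\]
It satisfies $z=z^*+O(d^{-1})$, and it determines $\omega$ for each chain. We call the four tubes $T_j=T+dz_j$ and the balls the \emph{pieces}. The $i$-th side of a chain carries a contact point $q$ between two pieces, and to it we assign the tension vector
\begin{equation}\label{tau}
\tau_q=t_{jk}\,\omega\,\zeta_i=t_{jk}\frac{z_k-z_j}{|z_k-z_j|}+O(d^{-2}).
\end{equation}

\begin{lemma}\label{config}
For large $d$ and all $p\in\B$, the following hold.
\begin{enumerate}
\item The pieces lie in $\{|y|\le5d\}$ and meet only at the contact points.
\item There is an $\R$-linear isomorphism $\Lambda_p:\C^4\to\R^8$, continuous in $p$, with $\|\Lambda_p\|\le Cd$ and
\[
\Lambda_pf(z(p),t,A)=(t-t^*,A-A^*,\alpha-\alpha^*,e-e^*)+O(d^{-1}).
\]
\end{enumerate}
The constants are independent of $d$ and $n$.
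\end{lemma}

\begin{proof}
(1) Each chain is within $O(d^{-1})$ of a straight one, and the first ball of a chain meets its tube only at the contact point. So we only need to check chains that lie in the same plane and leave the same tube.

Suppose that two rays form an angle $\theta$. Two points on them at distance at least $R$ from the vertex are more than $2$ apart if $R^2(1-\cos\theta)>2$. For the chains $14$ and $34$ we have $R=(3+e)/2\ge1.61$ and $\cos\theta=2/\sqrt{85}+O(d^{-1})$. Hence $R^2(1-\cos\theta)>2.02$ for large $d$. In the other plane $R=(3-e)/2\ge11/8$. There the limiting cosines are $-1/\sqrt{17}$ at $z_3$ and $-3/5$ at $z_2$, so $R^2(1-\cos\theta)>2.3$.

(2) Put $\tilde z=e^{-i\alpha/d}z$. For $j=1,2$ we have $|\tilde z_{j4}|^2-|\tilde z_{j3}|^2=4|z_3|\IM\tilde z_j$. By \eqref{lengths},
\[
\IM\tilde z_1=\frac{\sqrt{85}\,e}{2d}+O(d^{-2}),\qquad\IM\tilde z_2=-\frac{\sqrt5}{2d}+O(d^{-2}).
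\]
The functions $S$ and $Q$ are holomorphic and homogeneous of degrees $-2$ and $-1$. They are real on symmetric kites. Taylor expansion at $(\RE\tilde z_1,\RE\tilde z_2,\tilde z_3,\tilde z_4)$ gives
\begin{equation}\label{taylor}
d\,(\IM S,\IM Q)=\mathcal A(\alpha,e)+O(d^{-1}).
\end{equation}

Write $f=\mathsf M_z(t,A)+f(z,0,0)$, with $\mathsf M_z:\R^6\to\C^4$ linear. This map is injective. Indeed, if $\mathsf M_z(t,A)=0$, summing over $j$ gives $A=0$. The equations at $z_1$ and $z_2$ then force four tensions to vanish, and the fifth follows. Let $\Pi_z=(\mathsf M_z^T\mathsf M_z)^{-1}\mathsf M_z^T$. Since $f(z^*,t^*,A^*)=0$,
\[
\Pi_zf=(t-t^*,A-A^*)+O(d^{-1}).
\]
For $F\in\C^4$, define
\[
\Lambda_pF=\Big(\Pi_zF,\ (D\mathcal A)^{-1}\Big(-\frac d2\IM\sum F_j,\ -d\IM\sum\overline{(z_j-z_c)}F_j\Big)\Big).
\]
The expansion follows from \eqref{SQ} and \eqref{taylor}. The last two functionals are independent and vanish on the six-dimensional range of $\mathsf M_z$. Their common kernel is therefore that range, on which $\Pi_z$ is injective. Thus $\Lambda_p$ is an isomorphism.
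\end{proof}

\section{Linearization}\label{sec:lin}

From now on $d$ and $n$ are fixed, $N$ is large, and
\[
\delta=N^{-2/3}.
\]
Unless stated otherwise, constants may depend on $d,n,\beta,\mu$. They do not depend on $N$ or $p$. Let $V_0$ be the total volume of the pieces in $\M$, and set
\begin{equation}\label{scales}
a=\frac1v\Big(m+\frac{2\pi\gamma^2}{d^2}A\Big),\quad\Gamma=\frac{2\pi\gamma^2\ell}{d^2},\quad\lambda_0=\frac\beta{(a+\mu)(NV_0)^{2/3}},\quad\eps_q=\frac{\lambda_0\Gamma|\tau_q|}{2\pi}.
\end{equation}
Then $a>0$, and both $\lambda_0$ and the neck radii $\eps_q$ are comparable to $\delta$.

\subsection{The approximate surface}

We first allow a small mismatch at each contact. Let $b=(b_q)$, with $b_q=(b^0_\pm,b^1_\pm)\in\R^4$ and $|b|\le\delta^{1/3}$.

Take the two discs that meet at $q$, and place them in a plane with coordinates $(x_1,x_3)$, one above the other. We require their facing arcs to be graphs over the $x_1$-axis with values $b^0_\pm$ and slopes $b^1_\pm$ at $x_1=0$. The distance between the centers then differs from the sum of the radii by $O(|b|)$, and the segment joining them makes an angle $O(|b|)$ with the $x_3$-axis. Repeat the construction of Subsection \ref{chains}, using these distances as side lengths.

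This moves the pieces by $O(|b|)$. It also provides, for each $q$, orthonormal coordinates $(x,x_3)$, $x=(x_1,x_2)$, in which the mirror plane is $x_2=0$. All these objects depend continuously on $(p,b)$. In a cylinder $\{|x|,|x_3|\le4r_0\}$, with $r_0$ a small absolute constant, the two pieces are $\{x_3\ge h_+(x)\}$ and $\{x_3\le h_-(x)\}$. With $l^b_\pm(x)=b^0_\pm+b^1_\pm x_1$, we have
\begin{equation}\label{contact}
h_\pm-l^b_\pm=O(|x|^2),\qquad(h_+-l^b_+)-(h_--l^b_-)\ge c_0|x|^2.
\end{equation}

Fix a smooth function $\chi:[0,\infty)\to[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Write
\[
\eps=\eps_q,\qquad\chi_0=\chi(|x|/r_0),\qquad\chi_\eps=1-\chi(|x|/2\eps).
\]
In each cylinder, we replace the boundaries of the two pieces by the sheets
\begin{equation}\label{sheets}
x_3=\pm\chi_0\,\eps\arccosh(|x|/\eps)+\chi_\eps\,(h_\pm-\chi_0l^b_\pm),\qquad|x|\ge\eps.
\end{equation}
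For $|x|\le2\eps$ they form a catenoid. For $|x|\ge2r_0$ they agree with the boundaries of the pieces. By \eqref{contact}, for $|x|\ge2\eps$ they are at least $c_0(\delta+|x|^2)$ apart. We obtain a smooth, even, closed, embedded surface $\Sigma_0=\Sigma_0(p,b)\subset\M$. The circles $|x|=\eps_q$ are its \emph{waists}.

Let $r=\min(|x|,r_0)$ in the cylinders, and $r=r_0$ elsewhere. At scale $r$, the surfaces $\Sigma_0$ have uniformly bounded geometry. For a point $X\in\Sigma_0$, let $|w|_{k,X}$ be the $C^{k,1/4}$ norm of $w$ on the geodesic ball of radius $r(X)/2$, computed after dilating lengths by $1/r(X)$. We use the spaces of even functions with norms
\[
\|w\|_{\mathcal X}=\sup_Xr(X)^{-3/2}|w|_{2,X},\qquad\|f\|_{\mathcal Y}=\sup_Xr(X)^{1/2}|f|_{0,X}.
\]

We identify all the surfaces $\Sigma_0(p,b)$ with $\Sigma_0(p^*,0)$ by diffeomorphisms that commute with the reflection and depend continuously on $(p,b)$. On the necks we dilate $x$ by the ratio of the neck radii, and we interpolate in the region where $|x|$ is comparable to $r_0$. These ratios are bounded above and below. Hence the norms for different $(p,b)$ are equivalent, uniformly in $N$.

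Let $\mathcal H_\pm(h)=\pm\operatorname{div}\big(\nabla h/\sqrt{1+|\nabla h|^2}\big)$, so that $\mathcal H_\pm(h_\pm)=2$. For a vector $b'$ with the same number of entries as $b$, define
\[
W(b')=-\chi_\eps\,D\mathcal H_\pm(h_\pm)[\chi_0l^{b'}_\pm]
\]
on the sheets, and $W(b')=0$ elsewhere. This is linear in $b'$, and $\|W(b')\|_{\mathcal Y}\le C|b'|$.

\begin{lemma}\label{error}
The mean curvature of $\Sigma_0$ is $H_0=2+W(b)+E$, with $\|E\|_{\mathcal Y}\le C\delta^{1/2}$.
\end{lemma}

\begin{proof}
All the bounds below also hold for derivatives taken at scale $r$. Where $|x|\le4\eps$, the surface is a perturbation of size $O(\eps^2)$ of a catenoid of size $\eps$. So $E=O(1)$ there, and the weight $r^{1/2}$ is $O(\delta^{1/2})$.

Where $|x|\ge4\eps$, write \eqref{sheets} as $k+\tilde h$, with $\tilde h=h_\pm-\chi_0l^b_\pm$. Then $\mathcal H_\pm(\tilde h)=2+W(b)+O(|b|^2)$, and $|b|^2\le\delta^{2/3}$. For $|x|\le r_0$ we have $\mathcal H_\pm(k)=0$. The operator $\mathcal H_\pm$ is linear in the second derivatives, so
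\[
|\mathcal H_\pm(k+\tilde h)-\mathcal H_\pm(\tilde h)|\le C\big(|\nabla k||D^2\tilde h|+|\nabla\tilde h||D^2k|\big)\le C\eps/r.
\]
After multiplication by $r^{1/2}$, this is $O(\delta^{1/2})$. For $|x|\ge r_0$ we have $k=O(\delta|\log\delta|)$, and outside the cylinders $E=0$.
\end{proof}

\subsection{The linear estimate}

Let $\vartheta=1-\chi(|x|/2r_0)$ in the cylinders, and $\vartheta=1$ elsewhere. On the support of $\vartheta$, the surface $\Sigma_0$ coincides with the boundaries of the pieces. Given one vector $c_D\in\R^2$ for each piece $D$, define $Z(c)=\vartheta\,(c_{D,1}\nu_1+c_{D,2}\nu_2)$ on $\partial D$. On each piece, the matrix $\int_{\partial D}\vartheta\,\nu_i\nu_j$, $i,j\in\{1,2\}$, is positive definite. We call $w$ \emph{normalized} if
\begin{itemize}
\item $\int_{\Sigma_0}wZ(c)=0$ for all $c$;
\item on each waist, $w$ and its derivative transverse to the waist are orthogonal to $1$ and $x_1$.
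\end{itemize}

\begin{prop}\label{linear}
For large $N$ and every $f\in\mathcal Y$, there is a unique triple $(w,b',c)$, with $w\in\mathcal X$ normalized, such that
\[
Jw-W(b')-Z(c)=f\quad\text{on }\Sigma_0.
\]
Moreover, $\|w\|_{\mathcal X}+|b'|+|c|\le C\|f\|_{\mathcal Y}$.
\end{prop}

\begin{proof}
The operator $J:\mathcal X\to\mathcal Y$ has index zero. The number of normalization conditions equals the number of entries of $(b',c)$. So it suffices to prove the estimate. If it fails, there are solutions with $N\to\infty$, $\|f\|_{\mathcal Y}\to0$ and $\|w\|_{\mathcal X}+|b'|+|c|=1$. We pass to subsequences freely. In particular, $p$, $b'$ and $c$ converge.

\textbf{Step 1.} On the boundary of each limiting piece, away from its contact points, $w$ converges in $C^2_{\rm loc}$ to an even function $w_\infty$ with $|w_\infty|\le r^{3/2}$. The first variation of a constant mean curvature is $-J$ applied to the normal displacement. Hence $W(b')$ converges to $J\psi$, where
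\[
\psi=\chi_0\,l^{b'}_\pm\,\nu\cdot\partial_{x_3}.
\]
Thus $J(w_\infty-\psi)=Z(c)$ away from the contact points. Since $w_\infty-\psi$ is bounded, the singularities are removable. Testing with $\nu_1$ and $\nu_2$ gives $c=0$.

By Lemma \ref{jacobi}, $w_\infty-\psi$ is a combination of $\nu_1$ and $\nu_2$. It vanishes, by the first normalization and the identity $\vartheta\psi=0$. So $\psi=O(r^{3/2})$, which forces $b'=0$ and $w_\infty=0$.

\textbf{Step 2.} We now have $\|w\|_{\mathcal X}\to1$ and $\|Jw\|_{\mathcal Y}\to0$. By the Schauder estimates at scale $r$, there are points $X_N$ with $|w(X_N)|\ge c_0r_N^{3/2}$, where $r_N=r(X_N)$. By Step 1, $r_N\to0$. Dilate the corresponding neck by $1/r_N$, and divide $w$ by $r_N^{3/2}$.

If $r_N/\delta\to\infty$, the limit is a nonzero harmonic function on $\R^2\setminus\{0\}$ bounded by $|x|^{3/2}$. It extends across the origin. Its growth makes it affine, and its order of vanishing at the origin makes it zero. This is a contradiction.

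If $r_N/\delta$ stays bounded, the limit is a nonzero Jacobi field on a catenoid. In conformal coordinates $(u,\theta)$, with the waist at $u=0$, it satisfies
\[
(\partial_u^2+\partial_\theta^2+2\sech^2u)\,w=0,\qquad|w|\le Ce^{3|u|/2}.
\]
Its Fourier modes $0$ and $\pm1$ have zero Cauchy data at $u=0$, by evenness and the second normalization. So they vanish. For $k\ge2$, the modes $\pm k$ are combinations of $(k-\tanh u)e^{ku}$ and $(k+\tanh u)e^{-ku}$. Every nontrivial combination grows like $e^{k|u|}$ at one end. So these modes vanish too, which is again a contradiction.
\end{proof}

\section{Nonlinear estimates}\label{sec:nonlin}

\subsection{Bending and perturbing the surface}

Let $L=N\ell/2\pi$, which is comparable to $\delta^{-3/2}$. The map
\[
(y,s)\mapsto\big((L+y_2)\cos(s/L),\ (L+y_2)\sin(s/L),\ y_1\big)
\]
identifies $\M_N=\{y_2>-L\}\subset\M$ with the quotient of $\R^3$ minus the vertical axis by the rotation of angle $2\pi/N$. The Euclidean metric becomes
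\[
G_N=|dy|^2+(1+y_2/L)^2ds^2.
\]
On bounded sets, it differs from the flat metric by $O(L^{-1})$, together with its derivatives.

We call $(p,b,w)$ \emph{admissible} if $p\in\B$, $|b|\le\delta^{1/3}$, and $w$ has norm at most $\delta^{1/3}$ in the fixed space $\mathcal X$ of $\Sigma_0(p^*,0)$. Let $\Sigma_w$ be the normal graph of $w$ over $\Sigma_0(p,b)$, taken in the flat metric. Let $H_N$ be its mean curvature in the metric $G_N$. All estimates below are uniform over admissible triples.

\begin{lemma}\label{nonlinear}
For large $N$, the surface $\Sigma_w$ is embedded. In the ball of radius $c_0\delta$ about each of its points, it is a single graph whose rescaled $C^{2,1/4}$ norm is bounded. Moreover,
\[
H_N=H_0-Jw+\mathcal N,\qquad\|\mathcal N\|_{\mathcal Y}\le C\delta^{2/3}.
\]
\end{lemma}

\begin{proof}
At scale $r$, the perturbation has relative size $r^{1/2}\|w\|_{\mathcal X}\le C\delta^{1/3}$. By Young's inequality,
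\[
|w|\le C\delta^{1/3}r^{3/2}\le C\delta^{1/12}(\delta+r^2),
\]
which is much less than the distance between opposite sheets. This proves the first two claims.

At scale $r$, the Taylor remainder of the flat mean curvature is at most $Cr^{-1}(r^{1/2}\|w\|_{\mathcal X})^2\le C\delta^{2/3}$. Changing the metric adds a term of size $CL^{-1}r^{-1}$. Its norm in $\mathcal Y$ is at most $CL^{-1}\delta^{-1/2}\le C\delta$.
\end{proof}

The surface $\Sigma_w$ lifts to a closed embedded surface in $\R^3$, formed by four tori and $5N$ handles. It is connected. Three handles are needed to connect the tori, so its genus is
\begin{equation}\label{genus}
4+(5N-3)=5N+1.
\end{equation}
Let $\Omega$ be the domain that it bounds, and define $\phi$ and $\lambda$ as in \eqref{red}. Since $|\Omega|=N(V_0+o(1))$, we have $\lambda/\lambda_0\to1$. By uniqueness, $\phi$ has the symmetries of $\Omega$. It therefore descends to an even function on the exterior $\mathcal O$ of $\Sigma_w$ in $\M_N$. We subtract a constant from $\phi$ so that it vanishes at $(y,s)=(6d,0)$.

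\subsection{The potential}

For $j\in\Z/n\Z$, consider the cells
\[
\mathcal C_j=\{|y|\le6d,\ |s-jP|\le P/2\},\qquad\mathcal C_j^*=\{|y|\le7d,\ |s-jP|\le2P\}.
\]
Let $\mathcal O'$ be $\mathcal O$ with the balls of radius $r_0/4$ about the contact points removed. The symbol $C_d$ denotes a constant that depends only on $d$, and in particular not on $n$.

\begin{lemma}\label{potential}
Let $\Phi=\phi-y_1$. For large $N$,
\begin{equation}\label{oscest}
\osc_{\mathcal C_j\cap\mathcal O}\Phi\le C_d\|\nabla\Phi\|_{L^2(\mathcal C_j^*\cap\mathcal O')}.
\end{equation}
Moreover, $\|\nabla\phi\|_{L^2(\mathcal O)}\le C$, $|\phi|\le C$ on $\mathcal O\cap\{|y|\le6d\}$, and $\|\phi\|_{\mathcal Y}\le C\delta^{-1/4}$.
\end{lemma}

\begin{proof}
The function $\Phi$ is harmonic, and $\partial_\nu\Phi=0$ on $\Sigma_w$. Outside the balls of radius $r_0/4$, the geometry of $\mathcal C_j^*\cap\mathcal O$ is uniformly $C^{2,1/4}$, with bounds independent of $n$. The local estimates for the Neumann problem \cite{GT} therefore bound $|\nabla\Phi|$ by the right side of \eqref{oscest}, at all points at distance at least $r_0/2$ from the contacts and at least $1$ from $\partial\mathcal C_j^*$.

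Consider the points of $\mathcal O$ within distance $1$ of $\mathcal C_j$ and at distance at least $r_0$ from the contacts. Any two of them are joined by a path of length at most $C_d$ on which the gradient bound holds: take a segment and divert it along the boundaries of the pieces and of the balls of radius $r_0$. Inside such a ball, the maximum principle and Hopf's lemma show that $\Phi$ attains its extreme values on the boundary sphere. This proves \eqref{oscest}.

For the energy we use Kelvin's principle. Put $\Psi=\chi(|y|/6d)\,(y_2+y_2^2/2L)$ and
\[
\Xi=(1+y_2/L)^{-1}\big(\partial_{y_2}\Psi\,\partial_{y_1}-\partial_{y_1}\Psi\,\partial_{y_2}\big).
\]
This field is divergence free for $G_N$, uniformly bounded, and supported in $|y|\le12d$. It equals $e_3$ near $\overline\Omega$. Hence
\[
\int_{\mathcal O}|\nabla\phi|^2=-\int_{\Sigma_w}\phi\,\Xi\cdot\nu=\int_{\mathcal O}\nabla\phi\cdot\Xi\le C\|\nabla\phi\|_{L^2(\mathcal O)}.
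\]
This bounds the energy, and \eqref{oscest} then bounds $|\phi|$. Finally, the estimates for the Neumann problem at scale $c_0\delta$ give $|\nabla\phi|\le C/\delta$ on $\Sigma_w$. Interpolation gives the bound in $\mathcal Y$.
\end{proof}

\subsection{The forces}

Cutting $\Sigma_w$ along the images of the waists divides it into regions $\Sigma_D$, one for each piece. Define
\begin{equation}\label{force}
F_D=\frac1{\lambda\Gamma}\int_{\Sigma_D}\big(2+\lambda(ay_1+\phi)-H_N\big)\,\nu_y\,dS\in\C.
\end{equation}
Here the area and the normal refer to $G_N$, and $\nu_i=G_N(\nu,\partial_{y_i})$.

\begin{prop}\label{forces}
Uniformly over admissible triples, the force on the tube $T_j$ and the force on the $i$-th ball $D$ of the chain $jk$ satisfy
\begin{align*}
|F_{T_j}-f_j(z(p),t,A)|&\le C_0d^{-2}+C_dn^{-1/2}+o(1),\\
|F_D-d^{-3}t_{jk}\,\omega\,\xi_i|&\le C_dn^{-1}+o(1).
\end{align*}
Here $C_0$ is an absolute constant, and $o(1)\to0$ as $N\to\infty$ with $d$ and $n$ fixed.
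\end{prop}

\begin{proof}
It suffices to consider a sequence of admissible triples with $N\to\infty$ and $p$ convergent. We may pass to subsequences.

\textbf{Step 1: the capillary force.} Let $Y=\partial_{y_1}$ or $\partial_{y_2}$. Its covariant derivative is $O(L^{-1})$. If $\mathbf n$ is the outer conormal of $\Sigma_D$, the first variation formula gives
\[
-\int_{\Sigma_D}H_N\,Y\cdot\nu=\int_{\partial\Sigma_D}Y\cdot\mathbf n+O(L^{-1}).
\]
Closing $\Sigma_D$ with discs of area $O(\delta^2)$ and using the divergence theorem, we get $\int_{\Sigma_D}Y\cdot\nu=O(L^{-1}+\delta^2)$. Both errors are $o(\delta)$.

After dilation by $1/\eps_q$, the surface near a waist converges in $C^2$ to a catenoid. So the integral of $\mathbf n$ over the waist is $2\pi\eps_q$ times the unit vector along the axis, pointing to the neighboring piece, up to $o(\delta)$. By \eqref{scales},
\begin{equation}\label{flux}
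\frac1{\lambda\Gamma}\int_{\Sigma_D}(2-H_N)\,\nu_y=\sum_{q\in\partial D}\pm\tau_q+o(1),
\end{equation}
with the sign chosen so that $\pm\tau_q$ points away from $D$. For a ball, the sum is $t_{jk}\omega(\zeta_i-\zeta_{i-1})=d^{-3}t_{jk}\omega\xi_i$. For a tube, by \eqref{tau}, it is the last term of \eqref{model} up to $O(d^{-2})$.

\textbf{Step 2: the limiting potential.} Let $\mathcal O_\infty\subset\M$ be the exterior of the limiting pieces. By Lemma \ref{potential} and elliptic estimates, $\phi$ converges to a harmonic function $\phi_\infty$ on $\mathcal O_\infty$. The convergence is locally $C^1$ up to the boundary, away from the contact points. The limit has finite energy, is locally bounded, and satisfies $\partial_\nu\phi_\infty=\nu_1$. It also inherits \eqref{oscest}. Since $\phi$ is uniformly bounded on $\Sigma_w$ and the area near the contacts is small,
\begin{equation}\label{limit}
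\int_{\Sigma_D}(ay_1+\phi)\,\nu_y\to\int_{\partial D}(ay_1+\phi_\infty)\,\nu_y.
\end{equation}

\textbf{Step 3: the chains are negligible.} Let $\phi^0$ be as in Lemma \ref{dipole}, and put $u=\phi_\infty-\phi^0$. Then $\partial_\nu u=0$ on the tubes. On each ball, $\partial_\nu u=\nu_1-\partial_\nu\phi^0$ is bounded by $C_d$ and has zero mean, because $\phi^0$ is harmonic inside the ball. By \eqref{oscest},
\begin{equation}\label{oscu}
\osc_{\mathcal C_j\cap\mathcal O_\infty}u\le C_d\big(\iota_j+\|\nabla u\|_{L^2(\mathcal C_j^*\cap\mathcal O_\infty)}\big)
\end{equation}
with $\iota_j=1$. If $\mathcal C_j^*$ meets no ball, we may take $\iota_j=0$. Indeed, $u$ then has zero Neumann data in $\mathcal C_j^*$, and the proof of \eqref{oscest} applies to $u$ itself. The number of remaining cells is bounded by an absolute constant.

Multiply $\Delta u=0$ by $u$ and integrate, cutting off at distance $\eta$ from the contact points. Since $u$ is bounded there, the cutoff contributes $O(\eta^{1/2}\|\nabla u\|_{L^2})$, which tends to zero with $\eta$. We obtain
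\[
\|\nabla u\|_{L^2}^2=-\sum_{\text{balls }D}\int_{\partial D}u\,\partial_\nu u\le C_d\sum_{\text{balls }D}\osc_{\partial D}u\le C_d\big(1+\|\nabla u\|_{L^2}\big).
\]
Thus $\|\nabla u\|_{L^2}\le C_d$, independently of $n$.

On a ball $\int\nu_y=0$, so the right side of \eqref{limit} is bounded by $C_d$. On a tube $\int\nu_y=0$ over each cell, by rotational symmetry. Hence \eqref{oscu} and the Cauchy--Schwarz inequality give
\[
\Big|\int_{\partial T_j}u\,\nu_y\Big|\le C_d\Big(1+\sum_{k\in\Z/n\Z}\|\nabla u\|_{L^2(\mathcal C_k^*\cap\mathcal O_\infty)}\Big)\le C_dn^{1/2}.
\]
By Lemma \ref{dipole} and \eqref{scales},
\[
\frac1\Gamma\int_{\partial T_j}(ay_1+\phi^0)\,\nu_y=A+\sum_{k\ne j}\bar z_{jk}^{\,-2}+O(d^{-2}).
\]
Since $\Gamma^{-1}\le C_dn^{-1}$, the proposition follows from these estimates, \eqref{flux} and \eqref{limit}.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:proof}

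For an admissible triple, define a vector $\mathcal G(p,b,w)$ with the same entries as $p$, as follows. Its entry corresponding to the $i$-th ball $D$ of the chain $jk$ is $d^3F_D/(t_{jk}\omega)$. Its remaining eight real entries are $\Lambda_p(F_{T_1},\dots,F_{T_4})$. By Lemma \ref{config}, $\mathcal G=0$ if and only if all the forces vanish. By the same lemma and Proposition \ref{forces},
\[
|\mathcal G(p,b,w)-(p-p^*)|_\infty\le C_1d^{-1}+C_dn^{-1/2}+o(1),
\]
with $C_1$ absolute. We choose first $d$ and then $n$ so large that each of the first two terms is less than $1/300$. These choices do not depend on the physical parameters. For all large $N$ we then have
\begin{equation}\label{pmap}
p'=p-\mathcal G(p,b,w)\in\B.
\end{equation}

Next, let $(w',b',c)$ be the solution given by Proposition \ref{linear} of
\begin{equation}\label{wmap}
Jw'-W(b')-Z(c)=E+\mathcal N-\lambda(ay_1+\phi)\quad\text{on }\Sigma_0(p,b).
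\end{equation}
Functions on $\Sigma_w$ are pulled back to $\Sigma_0$ by the graph map.

\begin{prop}\label{fixed}
For all large $N$, the map $(p,b,w)\mapsto(p',b',w')$ has an admissible fixed point.
\end{prop}

\begin{proof}
By Lemmas \ref{error}, \ref{nonlinear} and \ref{potential}, the right side of \eqref{wmap} has norm at most $C(\delta^{1/2}+\delta^{2/3}+\delta^{3/4})$ in $\mathcal Y$. Proposition \ref{linear} and the uniform equivalence of the norms give
\[
\|w'\|_{\mathcal X}+|b'|\le C\delta^{1/2}\le\delta^{1/3}.
\]
Together with \eqref{pmap}, this shows that the set of admissible triples is mapped into itself.

Now fix $N$, and give $w$ the $C^2$ topology. The admissible set is convex and compact. Along a convergent sequence in it, the embedded surfaces $\partial\Omega$ converge in $C^2$ and are bounded in $C^{2,1/4}$. By elliptic estimates and uniqueness for the exterior Neumann problem, the traces of $\phi$ converge uniformly. Hence the forces converge. The right side of \eqref{wmap} also converges uniformly, and it is bounded in $C^{0,1/4}$. The estimate and the uniqueness in Proposition \ref{linear} then show that $(w',b')$ converges to the solution of the limiting problem, with $w'$ converging in $C^2$. So the map is continuous, and Schauder's fixed point theorem applies.
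\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Part (2) was proved in the introduction. For part (1), take the fixed point of Proposition \ref{fixed}. Since $w'=w$ and $b'=b$, equation \eqref{wmap} and Lemmas \ref{error} and \ref{nonlinear} give
\[
2+\lambda(ay_1+\phi)-H_N=Z(c).
\]
Since $p'=p$, all the forces \eqref{force} vanish. Thus $\int_{\Sigma_D}Z(c)\,\nu_y\,dS=0$ for every piece $D$. This is a linear system for $c_D$, whose matrix differs by $o(1)$ from the uniformly positive definite matrix $\int_{\partial D}\vartheta\,\nu_i\nu_j$. Hence $c=0$ for large $N$, and
\[
H=2+\lambda(aX_3+\phi)\quad\text{on }\partial\Omega.
\]
The constant subtracted from $\phi$ only changes the constant in this equation, so $\Omega$ solves \eqref{red} with $a>0$.

If $\partial\Omega$ is of class $C^{k,1/4}$ with $k\ge2$, then so is $\phi$ up to the boundary. The equation then gives $\partial\Omega\in C^{k+1,1/4}$. Therefore $\partial\Omega$ is smooth. It is connected, embedded and invariant under the rotation of angle $2\pi/N$, and by \eqref{genus} it has genus $5N+1$. Dilating $\Omega$ to volume $V$ gives a traveling bubble with velocity $\kappa g[\rho](\mu^\tin+a\mu^\tout)^{-1}e_3$.
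\end{proof}

\end{document}
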